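# Weierstrass polynomials and monic inversion for projective modules

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P$ and $Q$ be projective modules over $R[T]$, where $R$ is any commutative ring. We show that if $Q$ has smaller rank than $P$ and becomes a direct summand of $P$ after inverting a monic polynomial, then $Q$ is a direct summand of $P$. This answers a question of Roitman in full generality.

We also settle the case of equal rank $n$. Inverting a monic polynomial cannot identify two isomorphism classes if $n$ is invertible in $R$. In every characteristic dividing $n$ it can, even for local $R$.

## 1. Introduction

The affine Horrocks theorem says that a projective $R[T]$-module $P$ is free if $P_f$ is free for some monic polynomial $f$. The monic inversion problem asks what remains true when the free module is replaced by an arbitrary projective module $Q$. Its best known instance is a question of Roitman [Ro]: if $P_f$ has a unimodular element, does $P$ have one?

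Throughout, rings are commutative, and projective modules are finitely generated of constant rank.

**Theorem 1.1.** *Let $R$ be a ring and let $P$, $Q$ be projective $R[T]$-modules with $\operatorname{rank}Q<\operatorname{rank}P$. The following are equivalent:*

1. *$Q$ is a direct summand of $P$;*
2. *$Q_f$ is a direct summand of $P_f$ for some monic polynomial $f$;*
3. *$Q\otimes R((T^{-1}))$ is a direct summand of $P\otimes R((T^{-1}))$.*

Roitman's question is the case $Q=R[T]$. For local $R$ it was answered by Roitman [Ro, Lemma 10], and Roy extended this local result to arbitrary $Q$ [Roy, Theorem 1.1].

For a noetherian ring of dimension $d$, the question has mainly been studied when the rank $n$ of $P$ is large compared with $d$. The case $n>d$ follows from Plumstead's theorem [Pl]. Bhatwadekar and Sridharan treated $n=d$ over an infinite field [BS]. There are results for $2n\ge d+3$ under additional hypotheses [BK, KT]. Banerjee and Das treated $n=d$ for certain finitely generated rings, and record that the question is open in general even in that rank [BD].

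Roy's theorem excludes modules of equal rank. Here the question is whether $P_f\cong Q_f$ implies $P\cong Q$. This holds when both modules are extended from $R$ [BČ, Theorem 2.1.25]. We know of no earlier answer in general, even for local $R$. The answer depends on the rank.

**Theorem 1.2.** *Let $\Lambda$ be a ring and let $n\ge1$. The following are equivalent:*

1. *$n$ is a unit in $\Lambda$;*
2. *for every $\Lambda$-algebra $R$, projective $R[T]$-modules of rank $n$ which become isomorphic over $R((T^{-1}))$ are isomorphic;*
3. *for every $\Lambda$-algebra $R$, projective $R[T]$-modules of rank $n$ which become isomorphic after inverting a monic polynomial are isomorphic;*
4. *for every noetherian local $\Lambda$-algebra $R$, projective $R[T]$-modules of rank $n$ which become isomorphic after inverting $T$ are isomorphic.*

The only obstruction comes from the determinant of the given isomorphism (Proposition 4.2).

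Our starting point is an idea from Schäppi's work on the Hermite ring conjecture [Sch, Lemma 2.2]. Over a local ring, he perturbs a unimodular row of Laurent series by terms of high order so that one entry becomes a Weierstrass polynomial. The perturbation does not change the orbit, and the Weierstrass polynomial forces the row to be unimodular over the Laurent polynomial ring.

In §2 we turn this into a local approximation result of arbitrary precision for maps between projective modules. In §3 we show that patching costs only a bounded amount of precision. The global results follow in §4. The counterexamples are constructed in §5, which is the only section that uses higher $K$-theory. The rings occurring there are reducible hypersurfaces, which leaves the following open.

**Question 1.3.** Does $P_f\cong Q_f$ imply $P\cong Q$ in every rank if $R$ is a normal local domain?

## 2. Approximation along Weierstrass polynomials

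Put $t=T^{-1}$. For a ring $A$, let
$$O_A=A[t]_{1+tA[t]},\qquad A\langle T\rangle=O_A[t^{-1}]\subseteq A((t)).$$
The ring $A\langle T\rangle$ is the localization of $A[T]$ at all monic polynomials. We use two classical results, for which see [Qu] and [La, Chapters IV and V].

**Theorem 2.1** (Horrocks, Quillen, Suslin). *Let $V$ be a projective $A[T]$-module. If $V\otimes A\langle T\rangle$ is free, then $V$ is free. If $V_{\mathfrak m}$ is free for every maximal ideal $\mathfrak m$ of $A$, then $V$ is extended from $A$.*

We call $w\in A[t]$ a *Weierstrass polynomial* if it is monic, it is divisible by $t$, and its lower coefficients lie in the Jacobson radical $\operatorname{rad}A$. Since $A[t]/w$ is finite over $A$, each maximal ideal containing $w$ contains $\operatorname{rad}A$, and hence $t$. Thus $w$ is comaximal with every element of $1+tA[t]$ (compare [Sch, Lemma 2.1]). It follows that $A[t]/w^M=O_A/w^M$ and that
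$$\begin{matrix}A[t]&\longrightarrow&O_A\\ \downarrow&&\downarrow\\ A[t]_w&\longrightarrow&(O_A)_w\end{matrix}\tag{2.1}$$
is a Zariski patching diagram. The same is true after inverting $t$.

Let $P$ be a projective module over $R[T]$ or $R[t^{\pm1}]$, and let $A$ be an $R$-algebra. We write $P_A$ and $P_A\langle T\rangle$ for the scalar extensions to $A[t^{\pm1}]$ and $A\langle T\rangle$, and we abbreviate $P_R\langle T\rangle$ to $P\langle T\rangle$.

We present each projective module by a fixed idempotent matrix, so that homomorphisms become matrices. The *order* $\operatorname{ord}x$ of a homomorphism is the least $t$-adic order of its entries. We have $\operatorname{ord}xy\ge\operatorname{ord}x+\operatorname{ord}y$. An endomorphism $1+\nu$ of $P_A\langle T\rangle$ with $\operatorname{ord}\nu\ge N\ge1$ has determinant in $1+t^NO_A$, and it has an inverse of the same form. Hence
$$\Gamma_N(A)=\{g\in\operatorname{Aut}(P_A)\mid \det g=1,\ \operatorname{ord}(g-1)\ge N\}$$
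is a group.

The first lemma is a version of the auxiliary matrix of [Sch], with control of the determinant.

**Lemma 2.2.** *Let $x\colon Q\langle T\rangle\to P\langle T\rangle$ be a split injection, where $0\le\operatorname{rank}Q<\operatorname{rank}P$. There is a constant $c\ge0$ such that the following hold for all $R$-algebras $A$ and all $N\ge1$.*

*(a) For $a\in t^{N+c}O_A$ there is an automorphism $E(a)$ of $P_A\langle T\rangle$ with $\det E(a)=1+a$, $E(a)x=x$ and $\operatorname{ord}(E(a)-1)\ge N$. It is natural in $A$, and $E(0)=1$.*

*(b) If $x'\colon Q_A\langle T\rangle\to P_A\langle T\rangle$ satisfies $\operatorname{ord}(x'-x)\ge N+c$, then $x'=\gamma x$ for an automorphism $\gamma$ with $\det\gamma=1$ and $\operatorname{ord}(\gamma-1)\ge N$.*

*Proof.* Choose $y$ with $yx=1$. The module $\ker y$ has positive rank, so its trace ideal is the unit ideal. Thus there are finitely many $k_i\in\ker y$ and linear forms $\kappa_i$ on $P\langle T\rangle$ such that $\kappa_ix=0$ and the elements $c_i=\kappa_i(k_i)$ have sum $1$. Put
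$$E(a)=\prod_i\Bigl(1+\frac{a}{1+a(c_1+\dots+c_{i-1})}\,k_i\kappa_i\Bigr).$$
The $i$-th factor has determinant
$$\frac{1+a(c_1+\dots+c_i)}{1+a(c_1+\dots+c_{i-1})},$$
so $\det E(a)=1+a$. For (b), put $\gamma_0=1+(x'-x)y$ and $\gamma=\gamma_0E\bigl((\det\gamma_0)^{-1}-1\bigr)$. In both formulas the loss of order is bounded in terms of $y$, the $k_i$ and the $\kappa_i$. ∎

**Lemma 2.3.** *A split injection $x\colon Q\otimes R((t))\to P\otimes R((t))$ can be approximated to any order by split injections over $R\langle T\rangle$. If the ranks are equal and $\det x$ is induced by an isomorphism $\det Q_R\to\det P_R$, the approximations can be chosen with the same determinant.*

*Proof.* Truncate the matrices of $x$ and of a retraction, and multiply by the idempotents on both sides. For long truncations, the resulting maps $x'$, $y'$ satisfy $\operatorname{ord}(y'x'-1)\ge1$, so $y'x'$ is invertible over $R\langle T\rangle$. The determinant is corrected by Lemma 2.2(a), applied to $0\to P\langle T\rangle$. ∎

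Our aim is to replace $R\langle T\rangle$ by $R[t^{\pm1}]$ in this lemma. Call a projective $A[t^{\pm1}]$-module *admissible* if, for every prime $\mathfrak p$ of $A$, its localization at $\mathfrak p$ is extended from a projective $A_{\mathfrak p}[T]$-module. This property is local on $A$ and stable under base change.

**Definition 2.4.** An *approximation problem* consists of a noetherian ring $R$, a projective $R[T]$-module $P$ of rank $n\ge1$, and a split injection $x\colon Q\langle T\rangle\to P\langle T\rangle$ of one of two types.

- Type I: $Q$ is a projective $R[T]$-module of rank $m<n$.
- Type II: $Q$ is an admissible $R[t^{\pm1}]$-module of rank $n$, and $\det x$ is induced by an isomorphism $\det Q\to\det P_R$.

A *solution of precision $N$* over an $R$-algebra $A$ is a split injection $x'\colon Q_A\to P_A$ with admissible cokernel and $\operatorname{ord}(x'-x)\ge N$. In Type II we also require $\det x'=\det x$.

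Let $\mathfrak p$ be a prime of $R$ and let $s\notin\mathfrak p$. We say that an $R$-algebra $B$ is *near* $(\mathfrak p,s)$ if $s$ is a unit in $B$ and $\mathfrak pB\subseteq\operatorname{rad}B$. Over such an algebra, each $h\in1+\mathfrak pR_s[T]$ gives a Weierstrass polynomial
$$w=h(0)^{-1}t^dh,\qquad d>\deg h.\tag{2.2}$$

We first solve problems of Type I near a prime. The perturbation is chosen so that a maximal minor becomes a Weierstrass polynomial, up to a unit.

**Lemma 2.5.** *Given a problem of Type I and a prime $\mathfrak p$, there is an $s\notin\mathfrak p$ such that solutions of every precision exist over every algebra $B$ near $(\mathfrak p,s)$. Their cokernels can be taken to be extended from $B[T]$.*

*Proof.* Write $x=f^{-1}\varphi$, with $f\in R[T]$ monic and $\varphi\colon Q\to P$. Over the principal ideal domain $k(\mathfrak p)[T]$, choose bases $e_1,\dots,e_m$ of $Q$ and $e'_1,\dots,e'_n$ of $P$ such that $\varphi(e_j)$ is a multiple of $e'_j$.

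Define $\sigma(e_j)=e'_{j+1}$ and $\pi(e'_{j+1})=e_j$ for $1\le j\le m$, and let $\pi$ vanish on the remaining basis vectors. Then $\pi\sigma=1$, and $\pi\varphi$ is strictly triangular. By projectivity, $\sigma$ and $\pi$ lift to $R_s[T]$ for some $s\notin\mathfrak p$.

Let $q\in R[t]$ be a truncation of $f^{-1}\in R[[t]]$, let $M\ge\deg q$, and put
$$z=\sigma+T^Mq\varphi,\qquad x'=t^Mz=q\varphi+t^M\sigma.$$
The map $z$ is defined over $R_s[T]$, and $h=\det(\pi z)$ lies in $1+\mathfrak pR_s[T]$. Hence $z$ is a split injection over $B[T]_h$.

For a long truncation and large $M$, the map $x'$ is as close to $x$ as we wish. By Lemma 2.2(b), $z$ is then a split injection over $B\langle T\rangle$.

A prime of $B[T]$ containing $h$ does not contain $T$, because $h(0)$ is a unit. The corresponding prime of $B[t^{\pm1}]$ contains the Weierstrass polynomial (2.2), so it survives in $B\langle T\rangle$. Thus $z$ is a split injection at every prime of $B[T]$, and $x'$ is a solution of the required kind. ∎

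For Type II we use a *frame* of $P$ over $B$. This means a Weierstrass polynomial $w\in B[t]$ together with an isomorphism $\theta\colon B[t]_w^n\to(P_B)_w$.

Frames exist near every prime $\mathfrak p$. Indeed, lift a basis of $P\otimes k(\mathfrak p)[T]$ to a map $\theta\colon R_{\mathfrak p}[T]^n\to P_{\mathfrak p}$. By Nakayama's lemma, its cokernel is killed by some $h\in1+\mathfrak pR_{\mathfrak p}[T]$. This remains true over $R_s$ for a suitable $s\notin\mathfrak p$. Then (2.2) gives compatible frames over all algebras near $(\mathfrak p,s)$.

We write $\operatorname{SL}_n(A,I)$ for the kernel of reduction modulo $I$. Fix a frame and an integer $N\ge1$. After multiplication by a power of $w$, the matrix units of the basis $\theta$ are endomorphisms of $P_B$. Since $t$ divides $w$, the following holds for all large $M$:

> (∗) Through $\theta$, every $u\in\operatorname{SL}_n(O_B,w^M)$ is an automorphism of $P_B\langle T\rangle$ with determinant $1$ and $\operatorname{ord}(u-1)\ge N$. Moreover, $\operatorname{SL}_n(B[t],w^M)\subseteq\Gamma_N(B)$.

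The same $M$ works after any base change.

**Lemma 2.6.** *Let $A\to\bar A$ be surjective, and let $I\subseteq A$ be an ideal whose image $\bar I$ lies in $\operatorname{rad}\bar A$. Then $\operatorname{SL}_n(A,I)\to\operatorname{SL}_n(\bar A,\bar I)$ is surjective.*

*Proof.* By Gaussian elimination, the target is generated by elementary matrices $e_{ij}(a)$ with $a\in\bar I$ and by diagonal blocks
$$\operatorname{diag}(v,v^{-1})=e_{12}(v)e_{21}(-v^{-1})e_{12}(v)e_{12}(-1)e_{21}(1)e_{12}(-1)$$
with $v\in1+\bar I$. Lift $a$ to $I$, and lift $v$ and $v^{-1}$ separately to $1+I$. ∎

**Lemma 2.7.** *Let $(w,\theta)$ be a frame of $P$ over $B$, and let $Q$ be an admissible $B[t^{\pm1}]$-module. Let $x\colon Q\langle T\rangle\to P_B\langle T\rangle$ be an isomorphism whose determinant is induced by an isomorphism $\det Q\to\det P_B$. For every $M$ as in (∗), there is a $u\in\operatorname{SL}_n(O_B,w^M)$ such that $ux$ is induced by an isomorphism $Q\to P_B$.*

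*Proof.* Using (2.1), patch $Q_w$ and $O_B^n$ along $x^{-1}\theta$ to a projective $B[t]$-module $V$.

We claim that $V$ is free. Let $\mathfrak m$ be a maximal ideal of $B$. The ring $B_{\mathfrak m}\langle t\rangle$ is a localization of the local ring $B_{\mathfrak m}[T]_{1+(T)}$, and $w$ is a unit in it. Over this ring $V$ agrees with $Q$, so it is free by admissibility. By Theorem 2.1, in the variable $t$, the module $V$ is extended from $B$. Since $V/tV=B^n$, the claim follows.

A basis of $V$ gives a basis $\theta'$ of $Q_w$ such that
$$v=\theta^{-1}x\theta'\in\operatorname{GL}_n(O_B).$$
We may change $\theta'$ by any element of $\operatorname{GL}_n(B[t])$. First arrange that $v\equiv1\pmod t$. The hypothesis on $\det x$ shows that $\det v$ is a unit of $B[t]_w$. It is also a unit of $O_B$, hence of $B[t]$. Rescaling one basis vector gives $\det v=1$.

The element $t$ lies in the radical of $O_B/w^M=B[t]/w^M$. By Lemma 2.6 we can therefore arrange that $v\equiv1\pmod{w^M}$. Put $u=v^{-1}$. The isomorphisms $ux$ over $B\langle T\rangle$ and $\theta\theta'^{-1}$ over $B[t]_w$ agree on the overlap, so they patch. ∎

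In particular, Lemma 2.5 also holds for problems of Type II.

## 3. Contracting congruence subgroups

In this section $R$ is noetherian and $P$ is a projective $R[T]$-module of rank $n\ge1$. To patch local solutions, we need to split elements of $\Gamma_N$ over the overlap of two open sets. Quillen's splitting argument does this for elements homotopic to the identity.

If $P$ is extended from $R$, the substitution $t\mapsto\lambda t$ provides such a homotopy. For general $P$ this substitution is not defined. We apply it inside a frame instead, and assemble the resulting local homotopies by induction over a stratification. This induction is modelled on the localization theorem of Morel and Voevodsky [MV], although no result from that paper is used.

Suppose that an element $s_{\mathfrak p}\notin\mathfrak p$ is given for each prime $\mathfrak p$, such that the frames of §2 exist near $(\mathfrak p,s_{\mathfrak p})$. Put $\mathfrak a_0=0$. If $\mathfrak a_{i-1}\ne R$, choose a minimal prime $\mathfrak p_i$ over $\mathfrak a_{i-1}$. Choose a multiple $s_i\notin\mathfrak p_i$ of $s_{\mathfrak p_i}$ which lies in all the other minimal primes over $\mathfrak a_{i-1}$, and put $\mathfrak a_i=\mathfrak a_{i-1}+(s_i)$. Then
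$$s_i\mathfrak p_i\subseteq\sqrt{\mathfrak a_{i-1}}.$$
The ideals $\mathfrak a_i$ increase strictly, so $\mathfrak a_r=R$ for some $r$.

Say that an $R$-algebra $A$ has *level* $\le i$ if $\mathfrak a_iA=A$. Every algebra has level $\le r$, and only the zero ring has level $\le0$. If $A$ has level $\le i$, then:

- the localization $A^\flat=A_{1+\mathfrak a_{i-1}A}$ is near $(\mathfrak p_i,s_i)$;
- $A^\flat$ is the filtered colimit of the rings $A_{1-f}$ with $f\in\mathfrak a_{i-1}A$;
- for each such $f$, the ring $A_f$ has level $\le i-1$.

Let $c$ be the constant of Lemma 2.2 for $0\to P\langle T\rangle$.

**Lemma 3.1.** *Let $A$ have level $\le i$ and let $g\in\Gamma_{N+c}(A)$. There is an $h\in\Gamma_N(A[\lambda]^\flat)$ with $h\equiv1\pmod\lambda$ and $h\equiv g\pmod{\lambda-1}$.*

*Proof.* Put $B=A^\flat$ and $C=A[\lambda]^\flat$. Then $C$ is a $B$-algebra and $C/\lambda=C/(\lambda-1)=B$. The frame $(w,\theta)$ near $(\mathfrak p_i,s_i)$ is a frame over both rings. Choose $M$ as in (∗).

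We first contract an element $u\in\operatorname{SL}_n(B[t],w^M)$. Divide the entries of $u(\lambda t)-1$ by the monic polynomial $w^M$. The remainders vanish at $\lambda=0$, at $\lambda=1$ and at $t=0$, so they are divisible by $\lambda(1-\lambda)t$. Since $t\in\operatorname{rad}(C[t]/w^M)$, Lemma 2.6 gives
$$\varepsilon\in\operatorname{SL}_n\bigl(C[t],\lambda(1-\lambda)t\bigr)\quad\text{with}\quad\varepsilon\equiv u(\lambda t)\pmod{w^M}.$$
Then $U=u(\lambda t)\varepsilon^{-1}$ lies in $\operatorname{SL}_n(C[t],w^M)\subseteq\Gamma_N(C)$. Its values at $\lambda=0$ and $\lambda=1$ are $1$ and $u$.

Now put $\ell=1+\lambda(g-1)$ and $x=\ell E\bigl((\det\ell)^{-1}-1\bigr)$. This is an automorphism of $P_C\langle T\rangle$ with determinant $1$ and $\operatorname{ord}(x-1)\ge N$. Its values at $\lambda=0$ and $\lambda=1$ are $1$ and $g$.

By Lemma 2.7, there is a $u\in\operatorname{SL}_n(O_C,w^M)$ such that $h'=ux$ lies in $\Gamma_N(C)$. The values of $u$ at the two ends are
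$$u_0=h'|_{\lambda=0},\qquad u_1=h'|_{\lambda=1}\,g^{-1}.$$
These are automorphisms of $P_B$, so their matrices in the frame have entries in $B[t]_w\cap O_B=B[t]$. Thus $u_0,u_1\in\operatorname{SL}_n(B[t],w^M)$. Let $U_0$, $U_1$ be the contractions constructed above. Then $h=U_1^{-1}U_0u_0^{-1}h'$ has the required properties. ∎

Say that $\Gamma_{N'}$ is *$N$-contractible over $A$* if the following holds for every $A$-algebra $A'$: each $g\in\Gamma_{N'}(A')$ equals $h(1)$ for some $h\in\Gamma_N(A'[\lambda])$ with $h(0)=1$. For an ideal $I\subseteq A$, let $\Gamma_N(A',I)$ be the subgroup of elements congruent to $1$ modulo $IA'$.

The next lemma is Quillen's splitting argument [Qu], combined with the usual doubling of a ring along an ideal.

**Lemma 3.2.** *Let $f\in A$, and suppose that $\Gamma_{N'}$ is $N$-contractible over $A_{f(1-f)}$. For every ideal $I\subseteq A$, each $g\in\Gamma_{N'}(A_{f(1-f)},I)$ can be written as $g_1^{-1}g_2$ with $g_1\in\Gamma_N(A_{1-f},I)$ and $g_2\in\Gamma_N(A_f,I)$.*

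*Proof.* Let $e$ be the idempotent presenting $P$. The elements of $\Gamma_N(A',I)$ correspond to the matrices $\nu$ with entries in $t^NIA'[t]$ which satisfy
$$e\nu e=\nu,\qquad\det(1+\nu)=1.\tag{3.1}$$

Put $A''=A_{f(1-f)}$. The pair $(g,1)$ is an element of $\Gamma_{N'}(A''\times_{A''/IA''}A'')$. Contract it by a homotopy $(h_1,h_2)$. Then $h=h_1h_2^{-1}$ lies in $\Gamma_N(A''[\lambda],I)$, with $h(0)=1$ and $h(1)=g$.

Put $H(X,Y)=h(X+Y)h(X)^{-1}$. The matrix $H-1$ is divisible by $Y$. For large $k$, the matrix $H(X,f^kY)-1$ therefore lifts to one with entries in $t^NYIA_{1-f}[X,Y,t]$. The errors in the equations (3.1) are divisible by $Y$ and killed by a power of $f$, so they disappear when $k$ is increased.

Thus $H(X,f^kY)$ comes from $\Gamma_N(A_{1-f}[X,Y],I)$. Likewise, $H(X,(1-f)^kY)$ comes from $\Gamma_N(A_f[X,Y],I)$. Write $1=a+b$ with $a\in(1-f)^kA$ and $b\in f^kA$. Then $g=H(a,b)H(0,a)$ is the required factorization. ∎

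**Proposition 3.3.** *For every $N\ge1$ there is an $N'\ge N$ such that $\Gamma_{N'}$ is $N$-contractible over $R$.*

*Proof.* We show by induction on $i$ that, for each $N$, a single $N'$ works over all algebras of level $\le i$. The case $i=0$ is trivial.

Choose $N\le N_1\le N_2$ such that, over algebras of level $\le i-1$, the group $\Gamma_{N_1}$ is $N$-contractible and $\Gamma_{N_2}$ is $N_1$-contractible. Put $N'=N_2+c$.

Let $A$ have level $\le i$ and let $g\in\Gamma_{N'}(A)$. By Lemma 3.1 there are $f\in\mathfrak a_{i-1}A[\lambda]$ and $h_1\in\Gamma_{N_1}(A[\lambda]_{1-f})$ with
$$h_1\equiv1\pmod\lambda,\qquad h_1\equiv g\pmod{\lambda-1}.$$
The ring $A[\lambda]_f$ has level $\le i-1$. Over it we can contract $g$ by some $H(\mu)\in\Gamma_{N_1}(A[\lambda]_f[\mu])$. Then $h_2=H(\lambda)$ satisfies the same two congruences.

On the overlap, $h_1h_2^{-1}$ is congruent to $1$ modulo $\lambda(\lambda-1)$. The overlap has level $\le i-1$, so Lemma 3.2 gives $h_1h_2^{-1}=g_1^{-1}g_2$, where $g_1$ and $g_2$ lie in $\Gamma_N$ and are congruent to $1$ modulo $\lambda(\lambda-1)$. The elements $g_1h_1$ and $g_2h_2$ patch to an $h\in\Gamma_N(A[\lambda])$ with $h(0)=1$ and $h(1)=g$. ∎

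## 4. Direct summands and isomorphisms

We can now patch the local solutions of §2. Type II is treated first, since it is needed to compare solutions of Type I on an overlap.

**Theorem 4.1.** *Every approximation problem has solutions of every precision over $R$.*

*Proof.* Construct the stratification of §3 from elements $s_{\mathfrak p}$ which also satisfy the conclusion of Lemma 2.5 for the given problem. We prove by induction on $i$ that solutions of every precision exist over each noetherian $R$-algebra $A$ of level $\le i$. The case $i=0$ is trivial.

Fix $N$. Choose $N_0$ so large that composition with $\Gamma_{N_0}$ preserves solutions of precision $N$. By Proposition 3.3, choose $N_1$ such that $\Gamma_{N_1}$ is $N_0$-contractible over $R$. Let $N_2\ge N$ be large compared with $N_1$, in a way that depends only on $x$.

By §2 there is a solution of precision $N_2$ over $A^\flat$, with cokernel extended from $A^\flat[T]$. It descends to a solution $x_1$ with the same properties over some $A_{1-f}$, where $f\in\mathfrak a_{i-1}A$. By induction there is a solution $x_2$ of precision $N_2$ over $A_f$. Put $A''=A_{f(1-f)}$. We claim that
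$$gx_2=x_1\quad\text{for some }g\in\Gamma_{N_1}(A'').$$

In Type II, take $g=x_1x_2^{-1}$.

In Type I, we may assume the theorem for Type II over all noetherian rings. Lemma 2.2(b) gives an automorphism $\gamma$ of $P_{A''}\langle T\rangle$ with
$$\gamma x_2=x_1,\qquad\det\gamma=1,\qquad\operatorname{ord}(\gamma-1)\ge N_1.$$
Choose complements $K_j$ of the images of the $x_j$ over $A''[t^{\pm1}]$. As a map from $Q\oplus K_2$ to $Q\oplus K_1$, we have
$$\gamma=\begin{pmatrix}1&\beta\\0&\varphi\end{pmatrix}.$$
Here $K_1$ is extended from $A''[T]$ and $K_2$ is admissible. The equation $\det\gamma=1$ says that $\det\varphi$ is induced by the isomorphisms
$$\det K_2\cong\det P_{A''}\otimes(\det Q_{A''})^{-1}\cong\det K_1.$$
Thus $\varphi$ is a problem of Type II over $A''$. Replace $\varphi$ by a solution of high precision, and replace $\beta$ by a close approximation over $A''[t^{\pm1}]$. The resulting matrix $g$ proves the claim.

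By Lemma 3.2, $g=g_1^{-1}g_2$ with $g_1\in\Gamma_{N_0}(A_{1-f})$ and $g_2\in\Gamma_{N_0}(A_f)$. The maps $g_1x_1$ and $g_2x_2$ patch to a solution of precision $N$ over $A$. ∎

The solutions may have poles along $T=0$. Since the base ring in Theorem 4.1 need not be local, we can avoid these poles by moving the variable into the base ring.

*Proof of Theorem 1.1.* Only (3) ⇒ (1) needs proof. By Lemma 2.3 there is a split injection $x\colon Q\langle T\rangle\to P\langle T\rangle$. The modules, the map $x$ and a retraction are defined over a finitely generated subring, so we may assume that $R$ is noetherian.

The substitution $R[T]\to R[S][T]$, $T\mapsto T+S$, preserves monic polynomials. It turns $x$ into a problem of Type I over $R[S]$. By Theorem 4.1 there is a split injection
$$Q(T+S)\longrightarrow P(T+S)$$
of the pulled-back modules over $R[S][T^{\pm1}]$. Setting $T=1$ gives a split injection $Q(1+S)\to P(1+S)$ over $R[S]$. The map $R[T]\to R[S]$, $T\mapsto1+S$, is an isomorphism, so $Q$ is a direct summand of $P$. ∎

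**Proposition 4.2.** *Let $R$ be any ring and let $P$, $Q$ be projective $R[T]$-modules. Suppose that there is an isomorphism $Q\otimes R((t))\to P\otimes R((t))$ whose determinant is induced by an isomorphism $\det Q\to\det P$ over $R[T]$. Then $P\cong Q$.*

*Proof.* Repeat the preceding proof, using the second part of Lemma 2.3. The substitution $T\mapsto T+S$ now yields a problem of Type II. ∎

If the rank is invertible, a different substitution allows us to correct the determinant by a scalar.

**Proposition 4.3.** *Let $n$ be invertible in $R$. Projective $R[T]$-modules $P$, $Q$ of rank $n$ which become isomorphic over $R((t))$ are isomorphic.*

*Proof.* By Lemma 2.3 there is an isomorphism $x\colon Q\langle T\rangle\to P\langle T\rangle$. We may assume that $R$ is noetherian and connected. By Theorem 2.1, applied to $\det P\otimes(\det Q)^{-1}$, there is an isomorphism $\delta\colon\det Q\to\det P$. Write $\det x=v\delta$.

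For connected $R$ there is the standard decomposition
$$R((t))^\times=T^{\mathbb Z}\times R[T]^\times\times(1+tR[[t]]).$$
After changing $\delta$, we thus have $v\in T^d(1+tR[[t]])$ for some $d\in\mathbb Z$.

Now substitute $T\mapsto T^n+S$, that is, $t\mapsto t^n/(1+St^n)$. The image of $v$ lies in $T^{nd}(1+tR[S][[t]])$. Since $n$ is invertible, it equals $\rho^n$ for a unit $\rho$ of $R[S]((t))$.

The determinant of $\rho^{-1}x$ is the pullback of $\delta$. Lemma 2.3 and Theorem 4.1 therefore give
$$Q(T^n+S)\cong P(T^n+S)\quad\text{over }R[S][T^{\pm1}].$$
Setting $T=1$ shows that $Q\cong P$. ∎

## 5. Counterexamples in rank divisible by the characteristic

This section is independent of §§2–4 and has its own notation.

**Theorem 5.1.** *Let $k_0$ be a perfect field of characteristic $p>0$ and let $n$ be a positive multiple of $p$. There are a reduced noetherian local $k_0$-algebra $R$ of dimension $n$ and projective $R[T]$-modules $P$, $Q$ of rank $n$ such that $P_T\cong Q_T$ and $P\not\cong Q$.*

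We construct a module $P$ which has no endomorphism whose determinant is a unit times $T$. The argument has three steps.

1. Such an endomorphism gives a relation involving Adams operations in $NK_1(R)$.
2. Boundary maps carry this relation to $K_{n+1}$ of a truncated polynomial ring, where it forces a certain class to be divisible by $p$.
3. The Dennis trace shows that this class is not divisible by $p$.

We recall the facts about operations that we need; see [So], and [Le] and [CHW, Appendix B] for relative groups. On $K_j$ with $j\ge1$, the Adams operations $\psi^l=(-1)^{l-1}l\lambda^l$ are additive and natural. They commute with the maps in the long exact sequence of an ideal. On symbols of length $j$, the operation $\psi^l$ is multiplication by $l^j$. Put
$$\Psi=\sum_{l=1}^{n+1}(-1)^{l-1}\binom n{l-1}\frac{(n+1)!}{l}\,\psi^l,\qquad c=(n+1)!\,(n-1)!.$$
Then $\Psi=(n+1)!\,\gamma^{n+1}$ on $K_1$. On symbols of length $n+1$, it is multiplication by $(-1)^n(n+1)!\,n!=\pm nc$.

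Let $k=k_0(b_1,\dots,b_{n-1})$ be a rational function field, and put $F=k(T)$ and $C_s=F[x]/x^s$. We use the following case of [Mo, Theorem 0.1].

**Theorem 5.2** (Morrow). *For all $j$ and $r$, the map of pro-abelian groups $\{K_j^M(C_s)/p^r\}_s\to\{K_j(C_s)/p^r\}_s$ is surjective. The pro-abelian group $\{K_j(C_s)\}_s$ is $p$-torsion-free.*

Write $c=p^ec'$ with $p\nmid c'$. By Theorem 5.2 we can fix $s\ge s_1\ge2$ such that:

- (a) the $p^e$-torsion of $K_{n+1}(C_{s_1})$ maps to zero in $K_{n+1}(C_2)$;
- (b) the image of $K_{n+1}(C_s)$ in $K_{n+1}(C_{s_1})/p^{e+1}$ lies in the subgroup generated by symbols.

**Definition 5.3.** For $0\le i\le n$, let $A_i$ be the localization of $k[x,z_1,\dots,z_i]$ at the origin. Put
$$g_0=x^s,\qquad g_i=z_i(z_i-g_{i-1}),\qquad B_i=A_i/g_i,\qquad R=B_n.$$

The ring $R$ is reduced and local of dimension $n$.

We write $NK_j(B)=\ker(K_j(B[T])\to K_j(B))$, and similarly for pairs. These groups vanish for the regular rings $A_i$. For $i\ge1$ we have $B_i/z_i=A_{i-1}$, and $z_i\mapsto g_{i-1}$ defines a map of pairs
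$$\rho\colon(B_i,(z_i))\to(A_{i-1},(g_{i-1})).$$
We obtain homomorphisms
$$D\colon NK_j(B_i)\cong NK_j(B_i,(z_i))\xrightarrow{\ \rho\ }NK_j(A_{i-1},(g_{i-1}))\xrightarrow{\ \partial^{-1}\ }NK_{j+1}(B_{i-1}).$$
For $j\ge1$ they commute with $\Psi$.

Next we choose some closed points. We identify $A_0[T]/(1-xT)$ with $F$. For $0\le i\le n-1$, define a surjection $\epsilon_i\colon A_i[T]\to F$ recursively by
$$x\mapsto T^{-1},\qquad z_l\mapsto(1-b_l)^{-1}\epsilon_{l-1}(g_{l-1})\quad(l\le i).$$
It is well defined because it is induced by a local homomorphism $A_i\to A_0$. By induction, $\epsilon_i(g_i)\ne0$.

The closed point given by $\epsilon_i$ thus avoids both $g_i=0$ and $T=0$. Likewise, for $1\le i\le n$, the map $\epsilon_{i-1}\rho$ defines a regular closed point of $\operatorname{Spec}B_i[T]$ of codimension $i$. This point avoids $z_i=0$ and $T=0$. Pushing forward from these points gives maps
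$$\kappa_i\colon K_j(F)\to NK_j(A_i,(g_i)),\qquad\iota_i\colon K_j(F)\to NK_j(B_i).$$
Since $\rho$ becomes an isomorphism after inverting $z_i$, we have
$$\partial D\iota_i=\kappa_{i-1}.\tag{5.1}$$

Let $\xi=\iota_n(1)\in K_0(R[T])$. By Plumstead's theorem [Pl], projective $R[T]$-modules of rank greater than $\dim R=n$ have a free summand of rank one. Hence there is a projective module $P$ of rank $n$ with
$$[P]=n+\xi.$$

**Lemma 5.4.** *Suppose that $P$ has an endomorphism $\alpha$ with $\det\alpha\in R^\times T$. Then there are $a^+\in NK_1(R)$ and $u\in A_0^\times\subseteq F^\times$ with $\Psi(a^+)=\pm c\,\iota_n(uT)$.*

*Proof.* The value of $\det\alpha$ at the point supporting $\xi$ is $uT$ for some $u\in A_0^\times$. Let $a\in K_1(R[T^{\pm1}])$ be the class of $\alpha$.

Consider the Grothendieck $\lambda$-ring of projective $R[T^{\pm1}]$-modules with an automorphism. In it we have
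$$\gamma_Y([P,\alpha]-n)=\gamma_Y([P,\alpha]-[P,1])\cdot\gamma_Y([P,1]-n).$$
The left side is a polynomial of degree at most $n$ in $Y$, because $P$ has rank $n$. Taking the coefficient of $Y^{n+1}$ and passing to $K_1$ gives
$$\sum_{l=1}^{n+1}\gamma^l(a)\,\gamma^{n+1-l}(\xi)=0.$$

The Grothendieck group with supports in a regular closed point of codimension $n$ is infinite cyclic. Its multiplication is zero, and $\psi^l$ acts on it by $l^n$ [GS]. Hence $\gamma^i(\xi)\in\mathbb Z\xi$ for $i\ge1$, and $\gamma^n(\xi)=\pm(n-1)!\,\xi$.

By the projection formula, $\gamma^l(a)\xi=\iota_n(\gamma^l(uT))$. This vanishes for $l\ge2$, since $\gamma^l$ then vanishes on units. The relation therefore reduces to
$$\gamma^{n+1}(a)=\pm(n-1)!\,\iota_n(uT),$$
so $\Psi(a)=\pm c\,\iota_n(uT)$.

By the fundamental theorem, $K_1(R[T^{\pm1}])$ is the direct sum of $K_1(R)$, the group $T^{\mathbb Z}$, and two copies of $NK_1(R)$. Each summand is stable under $\Psi$. Take for $a^+$ the component of $a$ in the copy of $NK_1(R)$ coming from $R[T]$. ∎

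**Lemma 5.5.** *For every $u\in A_0^\times$, the image of $\sigma=D^n\iota_n(uT)\in NK_{n+1}(B_0)$ in $K_{n+1}(C_2)$ is not divisible by $p$.*

*Proof.* We first show that
$$\partial\iota_i(y\cdot b_i)=\pm\kappa_i(y)\qquad(1\le i\le n-1,\ y\in K_j(F)).\tag{5.2}$$
Put $q=\epsilon_{i-1}(g_{i-1})\in F^\times$ and $L=A_i[T]\otimes_{A_{i-1}[T]}F$. The ring $L$ is a localization of $F[z_i]$. Its spectrum contains the three distinct points $0$, $q$ and $q/(1-b_i)$, and $L/g_i=F\times F$ corresponds to the first two.

The function $1-(1-b_i)z_i/q$ takes the values $1$ and $b_i$ at the first two points. Its divisor is the third point. Thus the boundary of $(1,b_i)\in K_1(L/g_i)$ in $K_0(L,(g_i))$ is, up to sign, the class of the third point. Multiply this identity by $y$. Since $g_i$ is a non-zero-divisor on $L$, pushforward from $L$ to the regular ring $A_i[T]$ commutes with the boundary maps for $(g_i)$. This gives (5.2).

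By (5.1) and (5.2), $D\iota_{i+1}(y)=\pm\iota_i(y\cdot b_i)$. Iterating, we find
$$\partial\sigma=\pm\kappa_0\{uT,b_1,\dots,b_{n-1}\}.$$
Now invert $T$. The boundary map is linear over $K_*(A_0[T^{\pm1}])$, and it sends the unit $1-xT$ to $\pm\kappa_0(1)$. Hence
$$\sigma=\pm\{1-xT,uT,b_1,\dots,b_{n-1}\}+\sigma',\tag{5.3}$$
where $\sigma'$ comes from
$$K_{n+1}(A_0[T^{\pm1}])=K_{n+1}(A_0)\oplus\{T\}\cdot K_n(A_0).$$

Consider the Dennis trace $K_{n+1}(C_2)\to HH_{n+1}(C_2/\mathbb F_p)$. It is multiplicative and sends a unit $v$ to $\operatorname{dlog}v$. Its target is graded by the degree in $x$. Let $\tau$ be the component of degree one.

In degrees at most one, the Hochschild complexes of $C_2$ and $F[x]$ coincide. By the Hochschild–Kostant–Rosenberg theorem, $\tau$ takes values in the degree one part of $\Omega^{n+1}_{F[x]}$. Since $\Omega_F^{n+1}=0$, this is the line $F\omega$, where
$$\omega=dx\wedge\operatorname{dlog}T\wedge\operatorname{dlog}b_1\wedge\dots\wedge\operatorname{dlog}b_{n-1}.$$

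The form $\operatorname{dlog}(1-xT)$ begins with $-d(xT)$ in degree one. Thus only the constant term $u(0)\in k^\times$ of $u$ can contribute to $\tau$, and its contribution vanishes because $\Omega_k^n=0$. The symbol in (5.3) is therefore sent to $\pm T\omega$.

On the other hand, $\tau$ kills the image of $K_{n+1}(A_0)$, again because $\Omega_k^n=0$. It sends $\{T\}\cdot K_n(A_0)$ into $k\omega$. Hence $\tau(\sigma)\in(\pm T+k)\omega$ is nonzero. Since $p$ kills $F\omega$, the class $\sigma$ is not divisible by $p$. ∎

*Proof of Theorem 5.1.* The module $P/TP$ is free, since $R$ is local. Let $Q$ be the kernel of a surjection $P\to R[T]/(T)$. Then $Q$ is projective of rank $n$, and $Q_T=P_T$.

Suppose that $P\cong Q$. Then $P$ has an endomorphism with cokernel $R[T]/(T)$. Its determinant generates the Fitting ideal $(T)$. As $R$ is reduced, this determinant lies in $R^\times T$.

Take $a^+$ and $u$ from Lemma 5.4, and put $v=D^na^+$ and $\sigma=D^n\iota_n(uT)$. Then $\Psi(v)=\pm c\sigma$. Map this equation along $B_0[T]\to C_s\to C_{s_1}$. By (b), we can write $v=v_1+p^{e+1}v_2$ in $K_{n+1}(C_{s_1})$, with $v_1$ a sum of symbols. Thus
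$$\pm c\sigma=\pm nc\,v_1+p^{e+1}\Psi(v_2).$$

Since $p$ divides $n$, the right side is divisible by $p^{e+1}$. Hence $p^e(c'\sigma-pv_3)=0$ for some $v_3$. By (a), $c'\sigma=pv_3$ in $K_{n+1}(C_2)$. As $c'$ is prime to $p$, this contradicts Lemma 5.5. ∎

*Proof of Theorem 1.2.* The implication (1) ⇒ (2) is Proposition 4.3, and (2) ⇒ (3) ⇒ (4) are immediate.

Suppose that $n$ is not a unit in $\Lambda$. Then some residue field of $\Lambda$ has characteristic $p$ dividing $n$. Theorem 5.1, applied to the perfect closure of this field, shows that (4) fails. ∎
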